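\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\x}{\times}
\newcommand{\uE}{\underline{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title[PSC in high dimensions and groups with $2$-torsion]{Positive Scalar Curvature in high Dimensions and infinite Groups with $2$-Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a group with a cocompact classifying space for proper actions, for instance a hyperbolic group, an arithmetic group or a mapping class group. We prove that the spin bordism of $B\pi$ modulo classes of positive scalar curvature is, at the prime $2$, finitely generated over the polynomial ring on a Bott manifold. Hence, at this prime, the stable and the unstable existence problem agree in all but finitely many dimensions. In particular, the Gromov--Lawson--Rosenberg conjecture holds in all sufficiently large dimensions if the assembly map of $\pi$ is injective and the finite subgroups of $\pi$ are arbitrary $2$-groups.
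\end{abstract}

\maketitle

\section{Introduction}

For spin manifolds of dimension at least five, the existence of a metric of positive scalar curvature (psc) is a problem in bordism theory. Write $\Omega_n(X)$ for the spin bordism of a space $X$ and $\Omega_n^+(X)$ for the subgroup of classes with a psc representative. The surgery theorem has the following consequence.

\begin{thm}[\cite{gl}, \cite{rs01}]\label{bordism}
Let $M$ be a closed connected spin manifold of dimension $n\geq5$ with fundamental group $\pi$ and classifying map $f\colon M\to B\pi$. Then $M$ has a psc metric if and only if $[M,f]\in\Omega_n^+(B\pi)$.
\end{thm}

The object to be understood is therefore the quotient
\[
D_*(\pi):=\Omega_*(B\pi)/\Omega_*^+(B\pi).
\]
A first bound on its size comes from the orientation $\alpha\colon MSpin\to ko$. It was obtained by Stolz at the prime $2$ and by F\"uhring with $2$ inverted.

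\begin{thm}[\cite{st94}, \cite{fu}]\label{sf}
The kernel of $\alpha\colon\Omega_*(B\pi)\to ko_*(B\pi)$ is contained in $\Omega^+_*(B\pi)$.
\end{thm}

The Gromov--Lawson--Rosenberg conjecture asserts that $M$ has a psc metric if and only if Rosenberg's index in $KO_n(C_r^*\pi)$ vanishes. Its stable version allows $M$ to be replaced by $M\x B^k$ for some $k$. Here $B$ is a Bott manifold, i.e.\ a simply connected spin $8$-manifold with $\hat A(B)=1$. The stable version is true for finite groups \cite{rs95} and, by a theorem of Stolz \cite{st02}, whenever the real Baum--Connes assembly map of $\pi$ is injective. The conjecture itself has counterexamples in low dimensions \cite{schick}, \cite{dss}.

If $\pi$ has torsion, $ko_*(B\pi)$ is in general far from finitely generated over $\Z[B]$, and the published positive results proceed by computing it or its oriented analogue. They cover groups with periodic cohomology \cite{bgs}, some $2$-groups of small rank \cite{mal}, \cite{bgr}, atoral manifolds for abelian groups of odd order \cite{br}, \cite{ha21}, and certain infinite groups such as Fuchsian groups \cite{dp} and some groups $\Z^m\rtimes\Z/p$ \cite{dl}. We refer to \cite{st23} for a survey.

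Our result involves no such computation and puts no restriction on the finite subgroups or their centralizers. Let $\uE\pi$ denote the classifying space for proper actions. We assume that it can be chosen with finitely many equivariant cells. Examples are hyperbolic groups, arithmetic groups and mapping class groups, cf.\ \cite{lueck}.

\begin{thm}\label{main}
Let $\pi$ be a group with a finite model for $\uE\pi$. Then $D_*(\pi)\otimes\Z_{(2)}$ is a finitely generated $\Z_{(2)}[B]$-module.
\end{thm}

As a consequence the Bott factors can be cancelled.

\begin{thm}\label{destab}
Let $\pi$ be a group with a finite model for $\uE\pi$. There is a number $n_0$ with the following property. Let $M$ be a closed connected spin manifold of dimension $n\geq n_0$ with fundamental group $\pi$ such that $M\x B^k$ has a psc metric for some $k$.
\begin{enumerate}
\item An odd multiple of $[M,f]$ lies in $\Omega_n^+(B\pi)$.
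\item If all finite subgroups of $\pi$ are $2$-groups, then $M$ has a psc metric.
\item If $\pi$ is virtually torsion-free, then a covering of $M$ of odd degree has a psc metric.
\end{enumerate}
\end{thm}

Combining this with the theorem of Stolz just quoted gives:

\begin{cor}\label{glr}
Suppose that $\pi$ has a finite model for $\uE\pi$, that its finite subgroups are $2$-groups, and that its real assembly map is injective. Then the Gromov--Lawson--Rosenberg conjecture holds for spin manifolds with fundamental group $\pi$ in all sufficiently large dimensions.
\end{cor}

By \cite{ka}, \cite{ks} the corollary applies to all hyperbolic groups and all arithmetic groups without odd torsion, and to all crystallographic groups whose holonomy is a $2$-group. For $\pi=GL_m(\Z)$, say, a spin manifold of large dimension with vanishing index has a psc covering of odd degree. We do not treat the contribution of odd torsion to $D_*(\pi)$ at odd primes, and our proof gives no explicit value for $n_0$.

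The idea of the proof is the following. As in Baas--Sullivan theory we admit singularities whose links carry psc metrics, but now they are orbifold singularities of codimension at least three. The main step is an explicit bordism, built from the equation $hu=a(v)$ of a pitchfork bifurcation. Modulo psc manifolds it converts a free action of an involution into an action whose fixed set has a prescribed normal bundle. In effect a factor $B\Z/2$, which has cells in all dimensions, is replaced by a compact orbifold. After finitely many such steps only the twisted spin cohomology of a finite complex is left, and there a twisted form of Theorem \ref{sf} gives finite generation.

Several tools are due to others. The removal of singular strata by equivariant handles follows Hanke \cite{ha08}. The twisted form of Theorem \ref{sf} is deduced from Stolz's splitting and the twisted Anderson--Brown--Peterson splitting of Hebestreit and Joachim \cite{hj}. The reduction to small isotropy groups uses a theorem of Mathew, Naumann and Noel \cite{mnn} and an argument with Euler classes modelled on Duflot's \cite{duflot}.\bigskip

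\noindent\textbf{Overview.} Section \ref{orb} sets up bordism with orbifold singularities. Section \ref{psc} contains the geometric construction. In Section \ref{fin} we iterate it and prove Theorems \ref{main} and \ref{destab}.

\section{Bordism with Orbifold Singularities}\label{orb}

From now on $\pi$ is as in Theorem \ref{main} and $G$ denotes a subgroup of $\pi$. All actions are proper. A $G$-complex is \emph{finite} if it has finitely many equivariant cells, and a $G$-manifold is \emph{closed} if it is cocompact and has no boundary. Bundles, maps, bordisms and spin structures are equivariant, and bordisms are cocompact. We write $Y_{hG}$ for the Borel construction. Until the proof of Theorem \ref{destab}, spectra and bordism groups are localized at $2$, and \emph{finitely generated} means finitely generated over the Noetherian ring $\Z_{(2)}[B]$.

\begin{dfn}
Let $N$ be a subgroup of $G$. A spin $G$-manifold $X$ is \emph{$N$-admissible} if $X^g$ has codimension at least three for all $1\neq g\in N$. For $N=G$ we call it \emph{admissible}. Let $\cS_n(G)$ be the bordism group of closed admissible $n$-dimensional $G$-manifolds, with respect to admissible bordisms, modulo the classes of manifolds with an invariant psc metric.
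\end{dfn}

Then $\cS_*(G)$ is an $\Omega_*$-module, and induction from a subgroup $G'$ is a module map $\cS_*(G')\to\cS_*(G)$. Identifying $\Omega_*(BG)$ with the bordism of free $G$-manifolds, we get a map $\Omega_*(BG)\to\cS_*(G)$.

\begin{lem}\label{remove}
The kernel of $\Omega_*(BG)\to\cS_*(G)$ is $\Omega_*^+(BG)$.
\end{lem}

\begin{proof}
Let $W$ be an admissible bordism from a manifold $X_+$ with an invariant psc metric to a free $G$-manifold $X$. Suppose that the action on $W$ is not free, and let $J$ be a maximal isotropy group. The points whose isotropy group is conjugate to $J$ form a cocompact submanifold $F$ of codimension at least three with $\partial F\subset X_+$. It covers the compact manifold $F/G$.

Choose a handle decomposition of $F/G$ relative to its boundary and thicken it by the normal discs of $F$. This shows that the union of a collar of $X_+$ and a tubular neighborhood of $F$ is the trace of equivariant surgeries on $X_+$ of codimension at least three. By the equivariant surgery theorem \cite{bb}, \cite{ha08}, the other end of this trace has an invariant psc metric. Removing the trace from $W$ leaves a bordism of the same kind with fewer orbit types. After finitely many steps the action is free.
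\end{proof}

We now describe the orbifolds that will occur. The \emph{moving part} of a representation of a finite group is the sum of its non-trivial isotypic components. Let $P$ be a $G$-manifold without boundary and $N$ a finite normal subgroup of $G$. A map $\phi\colon X\to P$ from a closed $G$-manifold is called \emph{$N$-regular} if for all $x\in X$
\begin{itemize}
\item the isotropy group $G_x$ equals $N_{\phi(x)}$,
\item $d\phi_x$ is an isomorphism between the moving parts of the two tangent representations of $G_x$.
\end{itemize}
In this case $G/N$ acts freely on $X/N$, so $X$ maps to a closed spin manifold $Q$ with a free $G/N$-action. Adding invariant functions, we obtain an embedding $X\subset P\x Q\x\R^k$. The isotropy groups act trivially on its normal bundle, which therefore descends to $X/G$. Each $G_x$ acts on a spin structure of this normal bundle through a character $G_x\to\{\pm1\}$.

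\begin{dfn}
A \emph{cycle over $(P,N)$} is an $N$-regular map $X\to P$ with a spin structure on the normal bundle for which all these characters are trivial.

A \emph{twist} consists of a quaternionic line bundle $U\to P$ and invariant open sets $P_+,P_-$ covering $P$. We require that $N_p$ acts on $U_p$ through $\{\pm1\}$ for all $p$, and trivially for $p\in P_+\cap P_-$. Let $\chi_p$ be the trivial character of $N_p$ for $p\in P_+$, and the character by which $N_p$ acts on $U_p$ for $p\in P_-$. For a \emph{twisted cycle} we require instead that $G_x$ acts on the spin structure through $\chi_{\phi(x)}$.
\end{dfn}

If $P$ is $N$-admissible, every cycle is an admissible spin $G$-manifold. Let
\[
I(P,N)\subset\cS_*(G)\qquad\text{resp.}\qquad I^\chi(P,N)\subset\cS_*(G)
\]
be the submodule of classes of cycles resp.\ twisted cycles. Note that $I(P,1)$ is the image of $\Omega_*(P_{hG})$.

These cycles have a homotopy theoretic description. Put $\mathbf K=K(\Z/2,2)$. The Thom spectra of the fibers of $w_2\colon BSO\to\mathbf K$ form a local system $\cM$ of $MSpin$-modules on $\mathbf K$. For an $MSpin$-module $E$ set $\cM_E=\cM\wedge_{MSpin}E$.

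Given a twist, let $\ad U$ be the $SO(3)$-bundle associated with $U$. It has a canonical spin structure, on which $N_p$ acts by the same sign as on $U_p$. The bundle $\ad U$ descends to $P/N$, and over $P_+\cap P_-$ so does its spin structure. Hence the constant map over $P_+$ and $w_2(\ad U)$ over $P_-$ fit together to a map $\tau\colon(P/N)_{hG/N}\to\mathbf K$. In the untwisted case $\tau$ is constant. With $\Gamma_c$ denoting the spectrum of compactly supported sections, put
\[
E_n(P,N):=\pi_{n-\dim P}\bigl(\Gamma_c(P/N;\tau^*\cM_E)_{hG/N}\bigr).
\]
By Poincar\'e duality in the direction of $Q$, the elements of this group are represented by classes in the compactly supported $\tau$-twisted $E$-cohomology of the spaces $(P\x Q)/G$. An invariant map to a Thom space can be made transverse to the zero section, since it suffices to arrange this on each fixed set. The Pontryagin--Thom construction therefore identifies $MSpin_n(P,N)$ with the bordism group of $n$-dimensional twisted cycles.

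We use the prime $2$ part of Theorem \ref{sf} in its original form \cite{st94}. Let
\[
T\colon MSpin\wedge\Sigma^8BPSp(3)_+\to MSpin
\]
be the module map given by passing to total spaces of $\HP^2$-bundles. Then $T$ lifts to a split surjection of spectra onto the homotopy fiber of $\alpha$.

\begin{lem}\label{twisted}
The map $\alpha\colon MSpin_*(P,N)\to ko_*(P,N)$ is onto. If $P$ is $N$-admissible, its kernel maps to zero in $\cS_*(G)$.
\end{lem}

\begin{proof}
The local system $\cM$ is the push-forward along $w_2$ of the universal stable sphere bundle on $BSO$. By the Thom isomorphism, the pull-back of $\cM_E$ to $BSO$ is this sphere bundle smashed with $E$. By adjunction we get a bijection
\begin{equation}\label{ops}
[\cM,\cM_E]\cong E^0(BSO),
\end{equation}
where the left side denotes maps of local systems of spectra. It is natural in the module $E$. Restriction to a fiber corresponds to restriction to $E^0(BSpin)\cong E^0(MSpin)$.

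By \cite{abp} there is an equivalence $MSpin\to\prod_jE_j$, where each $E_j$ is a connective cover of $ko$ or a suspension of $H\Z/2$. One of its components is $\alpha$, and all components are given by classes which come from $BSO$. By \eqref{ops} it extends to an equivalence $\cM\to\prod_j\cM_{E_j}$; this is the twisted splitting of \cite{hj}. In particular $\alpha\colon\cM\to\cM_{ko}$ has a section $\sigma$, which proves the first claim.

The map $1-\sigma\alpha$ corresponds to a class in $MSpin^0(BSO)$ annihilated by $\alpha$. By Stolz's splitting this class is in the image of $T$. Using \eqref{ops} again, $1-\sigma\alpha$ factors through $T$ as a map of local systems. So each element of $\ker\alpha$ is represented by an $\HP^2$-bundle over a twisted cycle $X$, pulled back from $X/G$. Shrinking the fibers gives an invariant psc metric \cite[9.70]{besse}.
\end{proof}

\begin{lem}\label{excision}
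Let $P$ be closed and $N$-admissible, with or without a twist. Let $P_0\subset P$ be a cocompact submanifold, possibly with boundary, all of whose isotropy groups lie in $N$. Then $I^\chi(P,N)/I^\chi(P\setminus P_0,N)$ is finitely generated.
\end{lem}

\begin{proof}
By Lemma \ref{twisted} this module is a quotient of the cokernel of $ko_*(P\setminus P_0,N)\to ko_*(P,N)$. The cokernel embeds, up to a shift, in the homotopy of $\Gamma_c(P_0/N;\tau^*\cM_{ko})_{hG/N}$. Since $P_0/N$ is a finite free $G/N$-complex, this spectrum is built from finitely many suspensions of $ko$. Finally, $ko_*$ is finitely generated.
\end{proof}

\begin{lem}\label{change}
Let $P$ be $N$-admissible.
\begin{enumerate}
\item Let $V'\to P$ be a non-zero quaternionic bundle on whose fibers the groups $N_p$ act trivially, with projective bundle $\HP(V')$. Then $I(P,N)\subset I(\HP(V'),N)$.
\item Let $P$ be twisted and $O\subset P$ open and invariant. Let $\Lambda\to P$ be a quaternionic line bundle such that $N_p$ acts on $\Lambda_p$ through $\{\pm1\}$ for all $p$, and through $\chi_p$ for $p\in O$. Then $I^\chi(O,N)\subset I(S(\ad\Lambda\oplus\R),N)$.
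\end{enumerate}
\end{lem}

\begin{proof}
Both new manifolds are spin and $N$-admissible. In (1) the bundle descends to $(P\x Q)/G$. By the projective bundle theorem, integration along the fibers of $\HP(V')$ is onto in $MSpin$-cohomology. In (2) compose a twisted cycle with the section $(0,1)$. This adds $\ad\Lambda$ to the normal bundle and hence multiplies the characters by $\chi$.
\end{proof}

\section{Positive Scalar Curvature}\label{psc}

Besides sphere bundles, the construction below produces one further kind of psc manifold. It is fibered by products of two spheres, either of which may collapse.

\begin{lem}\label{metric}
Let $Z$ be a $G$-manifold, $L\to Z$ a Euclidean real line bundle and $\cE\to Z$ a Euclidean vector bundle. Let $q\colon\cE\to L$ be an equivariant quadratic form which in suitable local orthonormal frames equals $\frac12(|e_+|^2-|e_-|^2)$ on $\R^5\oplus\R^5$. Let $r$ be an invariant function and $t$ an invariant section of $L$. Assume that
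\begin{itemize}
\item the set $\{r\geq2|t|\}$ is cocompact and disjoint from $\partial Z$,
\item the locally defined functions $f_\pm=r/2\pm t$ have non-zero differentials where they vanish, and independent differentials where both vanish.
\end{itemize}
Then $\{e\in\cE\mid|e|^2=r,\ q(e)=t\}$ is a closed $G$-manifold with an invariant psc metric.
\end{lem}

\begin{proof}
Locally the equations read $|e_\pm|^2=f_\pm$, and reversing the unit vector of $L$ interchanges the two signs. Choose an invariant metric on $Z$ such that $df_+\perp df_-$ along $f_+=f_-=0$. Choose an invariant metric connection preserving the local splittings, and give $\cE$ the associated metric.

Let $\rho\colon\R\to\R$ be smooth and concave, with $\rho(x)=x$ for $x\leq\frac12$ and $\rho(x)=1$ for $x\geq2$. For $\lambda>0$ the equations
\[
|e_\pm|^2=\lambda^2\rho(f_\pm/\lambda)
\]
define an invariant submanifold. Rescaling $e_\pm$ by positive functions identifies it equivariantly with the given one.

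Multiply the induced metric by $\lambda^{-2}$ and let $\lambda\to0$. Around any sequence of points, a subsequence converges smoothly to a product of a Euclidean space and two further factors. Each of these is the unit sphere $S^4$ or a hypersurface
\[
\{(e,x)\in\R^5\x\R\mid|e|^2=\rho(cx)\},\qquad c>0.
\]
This hypersurface is convex and has at least four positive principal curvatures at each point. So every limit has positive scalar curvature. By cocompactness the same holds for small $\lambda$.
\end{proof}

The following proposition is the crucial step.

\begin{prop}\label{move}
Let $N$ and $H$ be finite normal subgroups of $G$ such that $N$ has index two in $N':=NH$. Let $Y$ be a closed $G$-manifold on which $H$ acts trivially. Let $\nu\to Y$ be a Euclidean vector bundle and $U\to Y$ a quaternionic line bundle. Assume that
\begin{enumerate}
\item the total space of $\nu$ is spin and $N$-admissible,
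\item $N'_w\subset N$ for every non-zero $w\in\nu$,
\item each $N'_y$ acts on $U_y$ through $N'/N=\{\pm1\}$.
\end{enumerate}
Let $\Sigma=S(\nu\oplus U\oplus\R)$, twisted by $U$, where $\Sigma_+$ is the complement of the south poles and $\Sigma_-$ the complement of the north poles. Then $\Sigma$ is $N'$-admissible and
\[
I(\nu,N)\subset I^\chi(\Sigma,N').
\]
\end{prop}

\begin{proof}
By (2) and (3), the isotropy groups of the $N'$-action on $\Sigma_+\cap\Sigma_-$ lie in $N$, so we do have a twist. The fixed set of $1\neq g\in N$ has codimension at least three by (1). An element of $N'\setminus N$ acts by $-1$ on the fibers of $U$ over its fixed points. Hence $\Sigma$ is $N'$-admissible.

Let $\phi\colon X\to\nu$ be a cycle over $(\nu,N)$.

\medskip\noindent\textbf{The zero set.}
The isotropy groups of $X$ act trivially on $U$. Adding a section of $U$ to $\phi$ therefore gives an $N$-regular map $\psi\colon X\to\nu\oplus U$. After a small perturbation $\psi$ is transverse to $Y$: on the moving parts this is automatic, and on the fixed sets it is generic. Then $X'=\psi^{-1}(Y)$ is a cycle over $(Y,N)$. We identify a tubular neighborhood of $X'$ with $X'\x_YD(\nu\oplus U)$ such that $\psi$ becomes the projection. Let $X_0$ be the closure of its complement. Radial projection turns $\psi$ into an $N$-regular map $X_0\to S(\nu\oplus U)$.

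The group $H\cap N$ acts trivially on $X'$, and $H/(H\cap N)\cong\Z/2$ acts freely. Put $X''=X'/H$. A point of $X''$ over $y$ has isotropy group $N_yH=N'_y$. Since $X''/G=X'/G$, the normal spin structure descends, and $X''$ is a cycle over $(Y,N')$. In particular $TX''\oplus\nu\oplus U$ has a spin structure, which pulls back to that of $X$ along $X'$.

Let $L\to X''$ be the real line bundle with $S(L)=X'$. The isotropy groups act on $L$ and on $U$ by the same sign, hence trivially on $\Hom_\R(U,L)$. So this bundle has an invariant section $a$ which is transverse to zero. Put $C=a^{-1}(0)$.

\medskip\noindent\textbf{A bordism.}
Let $\mathbb S\to X''$ be the sphere bundle of $L\oplus\nu\oplus U\oplus\R$, with points $(u,w,v,h)$. On $\mathbb S\x[0,2]$, with last coordinate $\mu$, consider the section
\[
e=(h-\mu,\,a,\,u,\,v)\qquad\text{of}\qquad\cE=\R\oplus\Hom_\R(U,L)\oplus L\oplus U.
\]
The quadratic form $q(s,a,u,v)=su-a(v)$ on $\cE$ is of the kind considered in Lemma \ref{metric}, and
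\[
q(e)=(h-\mu)u-a(v).
\]
The section $e$ is transverse to zero, also on the boundary. Its zero set $Z$ is a copy of the bundle of hemispheres $\{h\geq0\}\subset S(\nu\oplus\R)|_C$, with $\mu=h$.

We claim that outside $Z$ the section $q(e)$ of $L$ is transverse to zero, even for fixed $\mu$. Consider one of its zeros. If $(h-\mu,a)\neq0$, then $q(e)$ is a non-zero linear function of $(u,v)$. Its gradient is orthogonal to $(u,v)$ and hence tangent to the sphere. If $(h-\mu,a)=0$ and $v\neq0$, vary the point of $X''$ transversally to $C$. If $(h-\mu,a)=0$, $v=0$ and $u\neq0$, vary $h$. This proves the claim.

For small $\epsilon$ identify the neighborhood $\{|e|<3\epsilon\}$ of $Z$ with a disc bundle in $\cE|_Z$, in such a way that $e$ is the tautological section and $q$ is preserved. By (2), the isotropy groups of the points of $Z$ with $w\neq0$ act trivially on $L$. So $L|_Z$ has an invariant section $t$ which vanishes for $|w|\leq\frac14$ and which for $|w|\geq\frac12$ is pulled back from a section over $S(\nu)|_C$ transverse to zero. Extend $t$ to $\mathbb S\x[0,2]$, constant along the fibers for $|e|\leq2\epsilon$ and zero near and outside $|e|=3\epsilon$. If $\epsilon$ is small, the support of $t$ avoids $\{w=0\}$ and $\{\mu=2\}$. Define $r=\epsilon^2(\frac9{16}-|w|^2)$ on $Z$, and for small $\delta>0$ put
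\[
W=\{q(e)=\delta t\}\setminus\{|e|^2<r\}.
\]

The equation $q(e)=\delta t$ is regular for $|e|\geq\epsilon$, by the claim and cocompactness. For $|e|\leq2\epsilon$ it can only be singular where $e=0$ and $t$ is not transverse to zero. These points have $|w|<\frac12$ and have been removed. The same applies to its restriction to $\mu=0$. The functions $r/2\pm\delta t$ vanish only near $|w|=\frac34$. There $dr$ is radial and $t$ does not depend on the radius, so the hypotheses of Lemma \ref{metric} hold. Thus $W$ is a smooth cocompact $G$-manifold, whose boundary is the disjoint union of
\[
W_0=W\cap\{\mu=0\},\qquad W_1=W\cap\{|e|^2=r\},\qquad W_2=W\cap\{\mu=2\}.
\]
Since $W$ is cut out by a section of $L$, we have
\begin{equation}\label{tangent}
TW\oplus L\oplus\R\cong TX''\oplus\nu\oplus U\oplus L\oplus\R^2.
\end{equation}
Cancelling $L$ gives $W$ a spin structure. All isotropy groups of $W$ lie in $N'$. An element of $N$ has the same moving part on $TW$ as on $TY\oplus\nu$. For an element of $N'\setminus N$, the $(-1)$-eigenspace has dimension at least four by \eqref{tangent}. So $W$ is admissible.

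By Lemma \ref{metric}, $W_1$ has an invariant psc metric. On $W_2$ the equation says $u=a(v)/(h-2)$. For each $h$ this is a hyperplane in $L\oplus\nu\oplus U$ which projects isomorphically to $\nu\oplus U$. Hence $W_2$ is diffeomorphic to the sphere bundle $S(\nu\oplus U\oplus\R)$ over $X''$, which also has an invariant psc metric. We conclude that
\begin{equation}\label{null}
[W_0]=0\in\cS_*(G).
\end{equation}

\medskip\noindent\textbf{The new cycle.}
Consider the map $(w,v)\colon W_0\to\nu\oplus U$. Its zeros are the solutions of
\[
hu=0,\qquad|u|^2+h^2=1.
\]
These solutions are simple, so the map is transverse to $Y$. The zero set consists of two copies $\{h=\pm1\}$ of $X''$ and one copy $\{h=0\}$ of $S(L)=X'$.

Along $X'$ the bundle $L$ is trivialized by $u$. There the isomorphism \eqref{tangent} is, up to a homotopy which scales $a$ to zero, the identity on $TX'\oplus\nu\oplus U$ and a constant isomorphism on the remaining trivial summands. So the spin structure of $W_0$ near $X'$ agrees with that of $X$, up to a global change of orientation. Orient $W_0$ so that the two are opposite. Remove the tubular neighborhood $X'\x_YD(\nu\oplus U)$ from $W_0$ and glue in $X_0$. The resulting manifold $X_1$ is admissibly bordant to $X\sqcup W_0$, by attaching $X'\x_YD(\nu\oplus U)\x[0,1]$. By \eqref{null} we have $[X_1]=[X]$ in $\cS_*(G)$.

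It remains to make $X_1$ a twisted cycle over $(\Sigma,N')$. Outside the tubular neighborhoods $X''\x_YD(\nu\oplus U)$ of the two copies of $X''$, map $X_1$ to the equator $S(\nu\oplus U)$. On $X_0$ we use the map constructed above, and on $W_0$ the normalization of $(w,v)$. On this part all isotropy groups lie in $N$ and act trivially on $L$ and $U$. Hence the map is $N'$-regular there, and by \eqref{tangent} all characters are trivial.

Over each component of the two copies of $X''$, we may extend the map by sending the discs $D(\nu\oplus U)$ radially onto either hemisphere. Both extensions are $N'$-regular. They give the same character of $N'_y$ at the center, because the spin structure of $\Sigma$ is induced from that of $TY\oplus\nu\oplus U\oplus\R$, and an element of $N'_y$ has the same lift to the Clifford algebra of $T_yY\oplus\nu_y\oplus U_y$ at both poles. By \eqref{tangent} this character is trivial on $N_y$. So it is either trivial or the sign character of $N'/N$, and the alternative is locally constant and $G$-invariant. In the first case choose the northern hemisphere, in the second the southern one. Then $X_1$ is a twisted cycle.
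\end{proof}

\section{Finite Generation}\label{fin}

By \cite[Cor.~2.7]{lo} there is a $\pi$-vector bundle over $\uE\pi$ whose fibers are non-zero multiples of the regular representations of the isotropy groups. Let $V$ be its quaternionification, of rank $m$. We pull $V$ back to every proper $G$-space along the classifying map.

Call a finite $G$-complex $Y$ \emph{tame} if the image of $\Omega_*(Y_{hG})$ in $\cS_*(G)$ is finitely generated. By Stolz's theorem this map factors through the surjection onto $ko_*(Y_{hG})$. In view of Lemma \ref{remove}, Theorem \ref{main} says that $\uE\pi$ is tame.

\begin{lem}\label{thicken}
For each finite $G$-complex $Y$ there is a closed spin $G$-manifold $P$ with $G$-maps $Y\to P\to Y$.
\end{lem}

\begin{proof}
Let $Fr\to Y$ be the $Sp(m)$-frame bundle of $V$. The group $G$ acts freely on it, and $Fr/G$ is a finite $Sp(m)$-complex. Embed $Fr/G$ as a neighborhood retract in a representation and form the double of a compact invariant smooth neighborhood. Pull back the covering $Fr\to Fr/G$ to this double and divide by the free action of $Sp(m)$. The stable tangent bundle of the quotient $P$ is associated with a virtual representation of $Sp(m)$, so $P$ is spin.
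\end{proof}

\begin{prop}\label{cyclic}
Let $N$ be a finite normal subgroup of $G$, and let $P$ be a closed $N$-admissible $G$-manifold whose isotropy groups are cyclic $2$-groups. Then $I(P,N)$ is finitely generated. In particular, finite complexes whose isotropy groups are cyclic $2$-groups are tame.
\end{prop}

\begin{proof}
The second statement follows from the first and Lemma \ref{thicken}. We prove the first by induction on $d=\max_p[G_p:N_p]$, for all $G$ at once. For $d=1$ apply Lemma \ref{excision} with $P_0=P$.

Let $d>1$ and $F=\{p\in P\mid G_p\not\subset N\}$. The subgroups of a cyclic $2$-group are totally ordered. So for $p\in F$ there is a smallest subgroup $H_p\subset G_p$ not contained in $N$, and near $p$ the set $F$ is the fixed set of $H_p$. Hence $F$ is a closed submanifold on which $H_p$ is locally constant. By Lemma \ref{excision} it suffices to treat cycles over an open tubular neighborhood of $F$.

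Let $Y$ be a component of $F$, with normal bundle $\nu$, and let $H$ be the value of $H_p$ on $Y$. Cycles over the $G$-orbit of $\nu$ are induced from the stabilizer of $Y$, and there are finitely many such orbits. So we replace $G$ by this stabilizer and $N$ by its intersection with it. Now $H$ is normal in $G$, and $N$ has index two in $N'=NH$. For $y\in Y$ we have $N_y=H\cap N$ and $N'_y=H$.

Let $V'\subset V|_Y$ be the subbundle on which $H$ acts by its character of order two. By Lemma \ref{change}(1) we may replace $Y$ by $\HP(V')$ and $\nu$ by its pull-back. Let $U$ be the tautological line bundle. The $G$-isotropy group of a non-zero vector of $\nu\oplus U$ does not contain $H$. Hence it is a proper subgroup of $H$ and lies in $N$. Thus Proposition \ref{move} applies and gives $I(\nu,N)\subset I^\chi(\Sigma,N')$.

The same observation allows us to apply Lemma \ref{excision} to the equator of $\Sigma$. So it suffices to treat twisted cycles over the two open hemispheres. Those over the northern hemisphere are untwisted and give elements of $I(\Sigma,N')$. By Lemma \ref{change}(2), those over the southern hemisphere give elements of $I(\Sigma',N')$, where $\Sigma'$ is the sphere bundle $S(\ad U\oplus\R)$ over $\Sigma$.

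An isotropy group $G_p$ of $\Sigma$ or $\Sigma'$ is a subgroup of some $G_y$. Either it lies in $N$, or it contains $H$, and then $[G_p:N'_p]\leq[G_y:H]\leq d/2$. So $I(\Sigma,N')$ and $I(\Sigma',N')$ are finitely generated by induction.
\end{proof}

\begin{prop}\label{elementary}
Let $A\cong(\Z/2)^s$ be a central subgroup of $G$ and $Y$ a finite free $G/A$-complex. Then $Y$ is tame as a $G$-complex.
\end{prop}

\begin{proof}
Thickening and doubling $Y/G$, we may assume that $Y$ is a closed spin manifold with a free $G/A$-action. Let $z_1,\ldots,z_s$ be a basis of $A$ and $A_i=\langle z_1,\ldots,z_i\rangle$. Let $V_i\subset V$ be the subbundle on which $z_i$ acts by $-1$ and the other $z_j$ act trivially. Let $P_0$ be the fiber product over $Y$ of the bundles $\HP(V_i)$, with tautological line bundles $U_i$. By Lemma \ref{change}(1) we have $I(Y,1)\subset I(P_0,1)$.

Suppose that we have constructed a closed $A_{i-1}$-admissible manifold $P_{i-1}\to P_0$ on which $z_i,\ldots,z_s$ act trivially. Apply Proposition \ref{move} to it with $N=A_{i-1}$, $H=\langle z_i\rangle$, $\nu=0$ and $U=U_i$. Here
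\[
\Sigma=S(U_i\oplus\R)=\HP(U_i\oplus\mathbb H),
\]
and the $A_i$-isotropy groups act on the tautological line bundle $\Lambda$ through $\chi$. Put $P_i=S(\ad\Lambda\oplus\R)$. By Lemma \ref{change}(2),
\[
I(P_{i-1},A_{i-1})\subset I(P_i,A_i).
\]
Moreover $z_{i+1},\ldots,z_s$ act trivially on $P_i$, so we can continue. All isotropy groups of $P_s$ lie in $A$. Hence $I(P_s,A)$ is finitely generated by Lemma \ref{excision}.
\end{proof}

It remains to reduce the general case to these two. Let $\mathcal F$ be the class of cyclic $2$-groups and elementary abelian $2$-groups.

\begin{lem}\label{nil}
There is a finite $\pi$-complex $Y$ with isotropy groups in $\mathcal F$ such that $ko_*(Y_{h\pi})\to ko_*(B\pi)$ is onto.
\end{lem}

\begin{proof}
For a finite group $J$, the Borel-equivariant $J$-spectrum associated with $ko_{(2)}$ lies in the thick tensor ideal generated by the orbits with isotropy in $\mathcal F$ \cite[\S1.2]{mnn}. This has the following consequence. Let $X$ be a $J$-space on which every subgroup in $\mathcal F$ has a fixed point, and let $\widetilde X$ be the cofiber of $X_+\to S^0$. Then $ko\to ko\wedge\widetilde X^{\wedge k}$ is null as a map of spectra with $J$-action, for large $k$. Indeed, the $J$-spectra on which some smash power of $S^0\to\widetilde X$ is null form a thick tensor ideal containing those orbits.

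Let $Fr\to\uE\pi$ be the frame bundle of $V$. The subgroups of $\pi$ in $\mathcal F$ determine finitely many conjugacy classes of subgroups $J_1,\ldots,J_l$ of $Sp(m)$. Put $X=\coprod_iFr/J_i$. This is a bundle over $\uE\pi$ whose isotropy groups lie in $\mathcal F$, and every subgroup in $\mathcal F$ which preserves a fiber has a fixed point in it.

The fiberwise map $S^0\to\widetilde X$ defines a section $b$ of the local system $ko\wedge\widetilde X$ on $(\uE\pi)_{h\pi}\simeq B\pi$. By the first paragraph, some power of $b$ vanishes over the Borel construction of each orbit. Finitely many invariant open sets, each of which retracts to an orbit, cover $\uE\pi$. So a higher power $b^k$ vanishes globally. Let $Y$ be the $k$-fold fiberwise join of $X$. The fiberwise cofiber of $Y_+\to S^0$ is $\widetilde X^{\wedge k}$, and the claim follows from the long exact sequence.
\end{proof}

\begin{prop}\label{duflot}
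Every finite $\pi$-complex $Y$ with isotropy groups in $\mathcal F$ is tame.
\end{prop}

\begin{proof}
The flag bundle of $V$ induces a surjection in $ko$-homology of Borel constructions. So we may assume that $V=U_1\oplus\ldots\oplus U_m$ is a sum of quaternionic line bundles over $Y$. Then each isotropy group $\pi_y$ embeds in $\mathbb T=Sp(1)^m$, uniquely up to conjugation. Its elements of order at most two form a subgroup $A_y$ of the center $\{\pm1\}^m$.

We argue by induction on the number of non-cyclic subgroups of $\{\pm1\}^m$ which are contained in some $A_y$. If there are none, Proposition \ref{cyclic} applies. Otherwise choose a maximal one, say $A$, and let $Y_A=\{y\mid A_y=A\}$. This is a subcomplex on which $\pi_y\cong A$ is locally constant. The isotropy group of a component of $Y_A$ is central in the stabilizer of that component, since its elements are distinguished by their signs on the $U_i$. By Proposition \ref{elementary}, $Y_A$ is tame.

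\medskip\noindent\textbf{An Euler class.}
Let $J\subset\mathbb T$ be a finite subgroup which does not contain $A$. Then $A$ acts non-trivially on $\mathbb T/J$. So $C(\mathbb T/J)$ has a finite-dimensional subrepresentation on which $A$ acts by a non-trivial character, and this subrepresentation has a non-zero $J$-fixed vector. Taking sums, we find a real representation $R$ of $\mathbb T$, of dimension divisible by $8$, such that
\begin{itemize}
\item $R^A=0$,
\item $R^{\pi_y}\neq0$ for all $y\notin Y_A$,
\item $R^J\neq0$ for all cyclic $J\subset A$.
\end{itemize}
The associated bundle on $Y$, again called $R$, is spin. Let $\zeta\in ko^*(Y_{h\pi})$ be its Euler class, which acts on homology by the cap product.

The class $\zeta$ vanishes on each orbit outside $Y_A$. By induction over the cells,
\begin{equation}\label{rel}
\zeta^l\cdot ko_*\bigl(Y_{h\pi},(Y_A)_{h\pi}\bigr)=0\qquad\text{for some }l.
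\end{equation}
On an orbit in $Y_A$, the image of $\zeta$ in $KO^*(BA)$ comes from the equivariant Euler class in $RO(A)$. This class vanishes on all cyclic subgroups and is therefore zero. The map $ko^i(BA)\to KO^i(BA)$ is injective for $i\leq0$, so some power of $B$ annihilates $\zeta$ on this orbit. Another induction over the cells shows that
\begin{equation}\label{bott}
B^j\zeta^j\cdot\cH=0\qquad\text{for some }j,\text{ where }\cH:=ko_*((Y_A)_{h\pi}).
\end{equation}

\medskip\noindent\textbf{Stabilization of the powers of $\zeta$.}
Let $\mathcal R$ be the polynomial ring over $\Z_{(2)}$ on the Euler classes of the $U_i$. It acts on homology by lowering degrees. Call a graded $\mathcal R$-module \emph{eventually Artinian} if it becomes Artinian after dividing out the elements of degree at most $d$, for some $d$. This property passes to subquotients and extensions.

The homotopy fiber of $(Y_A)_{h\pi}\to B\mathbb T$ is a finite complex, namely the quotient by $\pi$ of the $\mathbb T$-frame bundle. By the Serre spectral sequence, the cohomology of $(Y_A)_{h\pi}$ with coefficients in $\Z_{(2)}$ or $\Z/2$ is finitely generated over $\mathcal R$. In degrees above $\dim Y$ the homology groups are finite and Pontryagin dual to cohomology groups. So the homology is eventually Artinian.

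The cofiber $ko/B$ has only finitely many non-zero homotopy groups, each equal to $\Z_{(2)}$ or $\Z/2$. Hence the $ko/B$-homology of $(Y_A)_{h\pi}$ is eventually Artinian. The same then holds for its submodule $\cH/B\cH$, for $\cH/B^j\cH$, and by \eqref{bott} for $\zeta^j\cH$. It follows that there is a $k$ such that
\begin{equation}\label{stable}
\zeta^k\cH=\zeta^{k+l}\cH\qquad\text{in all sufficiently large degrees.}
\end{equation}

\medskip\noindent\textbf{The induction step.}
Let $i\colon Y_A\to Y$ be the inclusion and $x\in ko_n(Y_{h\pi})$, with $n$ large. By \eqref{rel} we have $\zeta^lx=i_*x'$ for some $x'\in\cH$. By \eqref{stable} we have $\zeta^kx'=\zeta^{k+l}x''$ for some $x''\in\cH$. Hence
\[
\zeta^{k+l}(x-i_*x'')=0.
\]
By the Gysin sequence, $x-i_*x''$ comes from the sphere bundle $Y'=S(R^{\oplus(k+l)})$.

The isotropy groups of $Y'$ are subgroups of those of $Y$, and none of them contains $A$ because $R^A=0$. So $Y'$ is tame by induction. We have shown that in large degrees $ko_*(Y_{h\pi})$ is generated by classes coming from the tame complexes $Y_A$ and $Y'$. The remaining degrees contribute a finitely generated $\Z_{(2)}$-module. Hence $Y$ is tame.
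\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{nil} and Proposition \ref{duflot}, the image of $\Omega_*(B\pi)$ in $\cS_*(\pi)$ is finitely generated. By Lemma \ref{remove} this image is $D_*(\pi)\otimes\Z_{(2)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{destab}]
The hypothesis implies that $[M,f]\in D_n(\pi)$ is annihilated by a power of $B$. In a finitely generated graded module over $\Z_{(2)}[B]$ or $\Z[\frac12][B]$, the elements with this property form a finitely generated submodule. A fixed power of $B$ annihilates it, so it is zero in all large degrees. Thus (1) follows from Theorem \ref{main}.

Suppose that all finite subgroups of $\pi$ are $2$-groups. Then $B\pi\to\uE\pi/\pi$ is a $\Z[\frac12]$-homology equivalence to a finite complex. Hence $ko_*(B\pi)[\frac12]$ is finitely generated over $\Z[\frac12][B]$. By F\"uhring's part of Theorem \ref{sf}, $D_*(\pi)[\frac12]$ is a subquotient of this module, and so it is finitely generated as well. For large $n$ the class $[M,f]$ therefore vanishes in $D_n(\pi)$ both after localizing at $2$ and after inverting $2$. So it is zero, and Theorem \ref{bordism} gives (2).

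For (3) choose a torsion-free normal subgroup $\pi_0\subset\pi$ of finite index. Let $\pi'\subset\pi$ be the preimage of a Sylow $2$-subgroup of $\pi/\pi_0$. Then $\pi'$ has odd index, it acts cocompactly on $\uE\pi$, and its finite subgroups are $2$-groups. Apply (2) to the covering of $M$ with fundamental group $\pi'$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{abp} D.~W. Anderson, E.~H. Brown, F.~P. Peterson, \emph{The structure of the Spin cobordism ring}, Ann. of Math. 86 (1967).
\bibitem{bgr} N. B\'arcenas, L.~E. Garc\'ia-Hern\'andez, R. Reinauer, \emph{The Gromov--Lawson--Rosenberg conjecture for $\Z/4\x\Z/4$}, arXiv:2408.07895.
\bibitem{bb} L. B\'erard-Bergery, \emph{Scalar curvature and isometry group}, in: Spectra of Riemannian manifolds, Kaigai, 1983.
\bibitem{besse} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem{bgs} B. Botvinnik, P. Gilkey, S. Stolz, \emph{The Gromov--Lawson--Rosenberg conjecture for groups with periodic cohomology}, J. Differential Geom. 46 (1997).
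\bibitem{br} B. Botvinnik, J. Rosenberg, \emph{Positive scalar curvature for manifolds with elementary abelian fundamental group}, Proc. Amer. Math. Soc. 133 (2005).
\bibitem{dl} J.~F. Davis, W. L\"uck, \emph{The topological K-theory of certain crystallographic groups}, J. Noncommut. Geom. 7 (2013).
\bibitem{dp} J.~F. Davis, K. Pearson, \emph{The Gromov--Lawson--Rosenberg conjecture for cocompact Fuchsian groups}, Proc. Amer. Math. Soc. 131 (2003).
\bibitem{duflot} J. Duflot, \emph{Smooth toral actions}, Topology 22 (1983).
\bibitem{dss} W. Dwyer, T. Schick, S. Stolz, \emph{Remarks on a conjecture of Gromov and Lawson}, in: High-dimensional manifold topology, World Scientific, 2003.
\bibitem{fu} S. F\"uhring, \emph{A smooth variation of Baas--Sullivan theory and positive scalar curvature}, Math. Z. 274 (2013).
\bibitem{gl} M. Gromov, H.~B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).
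\bibitem{ha08} B. Hanke, \emph{Positive scalar curvature with symmetry}, J. Reine Angew. Math. 614 (2008).
\bibitem{ha21} B. Hanke, \emph{Positive scalar curvature on manifolds with odd order abelian fundamental groups}, Geom. Topol. 25 (2021).
\bibitem{hj} F. Hebestreit, M. Joachim, \emph{Twisted spin cobordism and positive scalar curvature}, J. Topol. 13 (2020).
\bibitem{ka} G. Kasparov, \emph{Equivariant KK-theory and the Novikov conjecture}, Invent. Math. 91 (1988).
\bibitem{ks} G. Kasparov, G. Skandalis, \emph{Groups acting properly on ``bolic'' spaces and the Novikov conjecture}, Ann. of Math. 158 (2003).
\bibitem{lueck} W. L\"uck, \emph{Survey on classifying spaces for families of subgroups}, Progr. Math. 248, Birkh\"auser, 2005.
\bibitem{lo} W. L\"uck, B. Oliver, \emph{The completion theorem in K-theory for proper actions of a discrete group}, Topology 40 (2001).
\bibitem{mal} A. Malhotra, \emph{The Gromov--Lawson--Rosenberg conjecture for some finite groups}, thesis, Sheffield, 2011, arXiv:1305.0455.
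\bibitem{mnn} A. Mathew, N. Naumann, J. Noel, \emph{Derived induction and restriction theory}, Geom. Topol. 23 (2019).
\bibitem{rs95} J. Rosenberg, S. Stolz, \emph{A ``stable'' version of the Gromov--Lawson conjecture}, Contemp. Math. 181 (1995).
\bibitem{rs01} J. Rosenberg, S. Stolz, \emph{Metrics of positive scalar curvature and connections with surgery}, Ann. of Math. Stud. 149 (2001).
\bibitem{schick} T. Schick, \emph{A counterexample to the (unstable) Gromov--Lawson--Rosenberg conjecture}, Topology 37 (1998).
\bibitem{st94} S. Stolz, \emph{Splitting certain MSpin-module spectra}, Topology 33 (1994).
\bibitem{st02} S. Stolz, \emph{Manifolds of positive scalar curvature}, in: Topology of high-dimensional manifolds, ICTP Lect. Notes 9, 2002.
\bibitem{st23} S. Stolz, \emph{Positive scalar curvature -- constructions and obstructions}, arXiv:2202.05904.
\end{thebibliography}

\end{document}
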